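# On the additive complexity of convex polytopes in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the equation $p_1+p_2=p_3+p_4$ has $O_\epsilon(N^{2+\epsilon})$ solutions in any set of $N$ points in convex position in $\mathbb R^3$. No algebraicity, curvature or separation is assumed, and the exponent $2$ is optimal. The proof feeds a weighted incidence estimate into an induction on $N$. We also obtain a discrete restriction estimate that is uniform over all strictly convex surfaces, and relate the result to Andrews' theorem on lattice polytopes.

## Section 1: Introduction and statement of results

Let $P\subset\mathbb R^3$ be a set of $N$ points in *convex position*, that is, the vertex set of a convex polytope. Its additive energy $E(P)$ is the number of solutions of

$$p_1+p_2=p_3+p_4,\qquad p_1,\dots,p_4\in P. \tag{1.1}$$

There are $2N^2-N$ trivial solutions, and the others correspond to parallelograms with vertices in $P$. (Throughout, $X\lesssim Y$ and $X=O(Y)$ mean $X\le CY$. The constant may depend on exponents such as $\epsilon$, but never on the point set.)

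Without convexity, $E(P)$ can have order $N^3$. A convex polygon has only $O(N^2)$ solutions, since a nonzero vector occurs at most twice as a difference of its vertices. That argument fails in space, where a prism repeats one vector $N/2$ times. Arithmetic also plays a role. For

$$P=\{(i,j,i^2+j^2):1\le i,j\le n\}, \tag{1.2}$$

the nontrivial solutions correspond to rectangles in a square grid, and $E(P)$ has order $N^2\log N$. Thus the strongest power bound that could hold in general is $E(P)\lesssim N^{2+\epsilon}$.

This bound is known under extra hypotheses. Bourgain and Demeter [BD15] proved $E(P)\lesssim\delta^{-\epsilon}N^2$ for $\delta$-separated points on a fixed compact $C^2$ surface with positive definite second fundamental form. For the paraboloid, the separation can be dropped by a theorem of Pach and Sharir [PS92]. Mudgal [Mu22] obtained partial results for arbitrary subsets of the sphere. Recently Jing and Wu [JW26] settled the problem for algebraic surfaces of bounded degree, where concentration on lines is the only obstruction; see also Hu [Hu26].

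In the plane, Cushman, Demeter and Wu [CDW26] proved the corresponding estimate for three summands on *every* strictly convex curve, using the linear order along the curve. A general convex polytope has no such order, no degree bound and no separation. We know of no earlier bound close to $N^2$ that covers it. The purpose of this paper is to prove one.

Our argument shares some features with the method of Iosevich, Rudnev and Ten [IRT03] for convex sequences. They count solutions through incidences with convex curves, attach weights to the curves, compare those weights with their average, and pass the resulting estimate through an induction. We borrow the comparison with the average; our induction is on the number of points instead of the number of summands. From [CDW26] and [JW26] we take the device of pairing nearby representations of a sum and then summing again over the difference vector. What is new is the incidence estimate, which uses order alone, and Lemma 6, which makes it applicable to an arbitrary polytope.

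### Statement of results

Define the *weight* of $c\in P+P$ by

$$r(c)=|\{p\in P:\ c-p\in P\}|.$$

Then $\sum_c r(c)=N^2$ and $\sum_c r(c)^2=E(P)$. List $P+P=\{c_1,c_2,\dots\}$ in order of non-increasing weight.

**Theorem 1.** *For every $\epsilon>0$ and every set $P$ of $N$ points in convex position in $\mathbb R^3$,*

$$|P+P|\gtrsim N^{2-\epsilon}, \tag{1.3}$$

$$r(c_t)\lesssim N^{1+\epsilon}t^{-1/2}, \tag{1.4}$$

$$E(P)\lesssim N^{2+\epsilon}. \tag{1.5}$$

*Remark.* The main assertion is (1.5). It gives (1.3) by Cauchy–Schwarz, and (1.4) because $t\,r(c_t)^2\le E(P)$. By (1.2), the factor $N^\epsilon$ in (1.5) cannot be replaced by a constant.

Theorem 1 should be compared with the following classical result [An63].

**Andrews' theorem in $\mathbb R^3$.** *A convex lattice polytope of volume $V>0$ has $O(V^{1/2})$ vertices.*

In Section 5 we show that, up to an $\epsilon$ in the exponent, this is a special case of (1.3). Theorem 1 also has an analytic form. For a trigonometric polynomial $f$ on $\mathbb R^3$ put

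$$\|f\|_4^4=\lim_{T\to\infty}(2T)^{-3}\int_{[-T,T]^3}|f(t)|^4\,dt .$$

**Corollary 2.** *For $P$ as in Theorem 1 and arbitrary complex coefficients $\gamma_p$,*

$$\Big\|\sum_{p\in P}\gamma_p\,e^{2\pi i\,p\cdot t}\Big\|_4\lesssim N^\epsilon\Big(\sum_{p\in P}|\gamma_p|^2\Big)^{1/2}. \tag{1.6}$$

*Remark.* In particular, (1.6) holds for any $N$ frequencies on any strictly convex surface, with a constant that depends only on $\epsilon$.

## Section 2: Incidence theorems

The weighted estimate in [IRT03] rests on the Szemerédi–Trotter theorem, which requires any two curves to meet in a bounded number of points. Our curves are the fibres $P\cap(c-P)$, and two of these can share arbitrarily many points. We therefore compare each fibre with a second, transversal family, formed by the translates of a fixed chord. This section sets up that comparison.

Write $p=(x(p),y(p),z(p))$. Call a finite set $P$ a *cap* if its points carry numbers $\xi(p),\eta(p)$ such that $x$ and $\eta$ are injective on $P$, and

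$$D(p,q):=z(q)-z(p)-\xi(p)\big(x(q)-x(p)\big)-\eta(p)\big(y(q)-y(p)\big)>0 \tag{2.1}$$

whenever $q\ne p$. Thus $\xi(p),\eta(p)$ are the slopes of a supporting plane at $p$. Subsets of caps are caps. Put

$$\Lambda(V)=\sup\{E(A)/|A|^2:\ A\text{ a cap},\ 1\le|A|\le\max(V,1)\}.$$

This function is non-decreasing, and $\Lambda(V)\le V$ for $V\ge1$.

Fix a cap $P$ with $N\ge2$ points, and let $L=1+\lceil\log_2N\rceil$. To distinct $p,q\in P$ attach two slopes, both symmetric in $p$ and $q$:

$$a(p,q)=-\frac{\xi(q)-\xi(p)}{\eta(q)-\eta(p)},\qquad b(p,q)=\frac{y(q)-y(p)}{x(q)-x(p)}.$$

Expanding (2.1) gives, for $q,q'\ne p$,

$$D(q,p)+D(p,q')-D(q,q')=\big(\eta(q)-\eta(p)\big)\big(x(q')-x(p)\big)\big(b(p,q')-a(p,q)\big). \tag{2.2}$$

Taking $q'=q$, we obtain

$$\big(\eta(q)-\eta(p)\big)\big(x(q)-x(p)\big)\big(b(p,q)-a(p,q)\big)=D(p,q)+D(q,p)>0. \tag{2.3}$$

In particular $a(p,q)\ne b(p,q)$.

For real $\varphi$ let $\xi_\varphi=\xi+\varphi\eta$. If $e=(X,\varphi X,Z)$ with $X>0$, and both $w$ and $w+e$ lie in $P$, then two applications of (2.1) give

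$$\xi_\varphi(w)<Z/X<\xi_\varphi(w+e). \tag{2.4}$$

This is the spatial counterpart of the separation of chord directions used in [CDW26].

**Ranges.** Let $\Phi$ be the set of all the numbers $a(p,q)$ and $b(p,q)$, so $|\Phi|\le N^2$. List $\Phi$ in increasing order and subdivide the list dyadically. This gives a tree of blocks of consecutive elements, which we call *ranges*. The root is $\Phi$, each range has at most two children, and the ranges of each depth partition $\Phi$. There are at most $2L$ depths, and the deepest ranges are singletons. Ranges of different depths are regarded as different.

For a range $I$, with least and greatest elements $I^-$ and $I^+$, define a partial order on $P$ by

$$p\prec_I q\quad\Longleftrightarrow\quad \xi_\varphi(p)<\xi_\varphi(q)\ \text{ for all }\varphi\in[I^-,I^+].$$

It is enough to check the two endpoints. We shall use the following fact:

$$\text{if } x(p)<x(q)\text{ and } b(p,q)\in I,\text{ then } q\not\prec_I p,\text{ and either } p\prec_I q \text{ or } a(p,q)\in I. \tag{2.5}$$

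Indeed, the affine function $\varphi\mapsto\xi_\varphi(q)-\xi_\varphi(p)$ is positive at $b(p,q)$ by (2.4), and it vanishes only at $a(p,q)\in\Phi$.

**Boxes.** Given $I$, define two rank functions

$$\rho^\pm(p)=|\{q\in P:\ \xi_{I^\pm}(q)<\xi_{I^\pm}(p)\}|.$$

Then $p\prec_I q$ exactly when both ranks of $q$ exceed those of $p$. For integers $0\le k^\pm<L$ and $i^\pm\ge0$, the *$I$-box* with *scales* $k^\pm$ and *indices* $i^\pm$ is

$$\{w\in P:\ i^\pm\le\lfloor\rho^\pm(w)/2^{k^\pm}\rfloor\le i^\pm+2\ \text{ for both signs}\}.$$

Each point lies in at most $9L^2$ of the $I$-boxes. A pair $p\prec_I q$ *fits* this box if, for both signs,

$$2^{k^\pm}\le\rho^\pm(q)-\rho^\pm(p)<2^{k^\pm+1},\qquad i^\pm=\lfloor\rho^\pm(p)/2^{k^\pm}\rfloor .$$

Every such pair fits exactly one $I$-box, and that box contains both $p$ and $q$.

Finally, for $C\subset P$, say that a vector $e=(X,\varphi X,Z)$ with $X>0$ is *incident* to $(I,C)$ if $\varphi\in I$ and $e\in C-C$.

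**Theorem 3.** *Let $p_0\prec_Ip_1\prec_I\dots\prec_Ip_n$, and fix a vector $e$. At most $3L^2$ of the pairs $(p_j,p_{j+1})$ fit an $I$-box $C$ such that $e$ is incident to $(I,C)$.*

*Proof.* Otherwise four of these pairs fit such boxes $C_1,\dots,C_4$ with the same scales. List them in their order along the chain. Both indices increase by at least one from each box to the next. Hence both indices of $C_4$ exceed those of $C_1$ by at least three, and so $w\prec_Iw'$ for all $w\in C_1$ and $w'\in C_4$.

Choose $w_1,w_1+e\in C_1$ and $w_4,w_4+e\in C_4$. Since $\varphi\in I$, we have $\xi_\varphi(w_1+e)<\xi_\varphi(w_4)$. But (2.4) gives $\xi_\varphi(w_4)<Z/X<\xi_\varphi(w_1+e)$, a contradiction. $\square$

The next statement converts a bound on weighted incidences into a second moment estimate. Its proof is in the Appendix.

**Theorem 4.** *Let $(I_\lambda,C_\lambda)_{\lambda\in\Omega}$ be a finite family with $\emptyset\ne C_\lambda\subset P$, and let $S=\sum_\lambda|C_\lambda|$. Give its members non-negative weights with sum $Q>0$. Suppose that the members incident to any one vector have total weight at most $W$, and put $V=4SW/Q$.*

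*Then there is a subfamily $\Omega'$ of weight at least $3Q/4$ such that the function*

$$g(e)=\sum_{\substack{\lambda\in\Omega'\\ e\text{ incident to }(I_\lambda,C_\lambda)}}|\{w\in C_\lambda:\ w+e\in C_\lambda\}|$$

*satisfies*

$$\sum_e g(e)^2\le S\,V\Lambda(V). \tag{2.6}$$

The right-hand side involves only caps with at most $V$ points. This is what allows the induction.

## Section 3: Proof of Theorem 1

We first reduce to caps. Choose linear coordinates in which $x$ is injective on $P$. For each $p\in P$, the linear functionals whose minimum on $P$ is attained only at $p$ form a nonempty open set. Choose one with a nonzero $z$-coefficient, and split $P$ in two according to the sign of that coefficient. After reflecting the $z$-axis for one part and slightly perturbing the functionals, both parts are caps.

Since $E(P)=\|\sum_{p\in P}e^{2\pi ip\cdot t}\|_4^4$, the triangle inequality reduces (1.5) to

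$$\Lambda(N)\lesssim N^\epsilon. \tag{3.1}$$

From now on $P$ is a cap with $N\ge2$ points.

### The fibres

Suppose $r(c)\ge2$. Then $c/2\notin P$, since by (2.1) no point of $P$ is the midpoint of two others. Consequently

$$R_c=\{p\in P:\ c-p\in P,\ \ \eta(p)<\eta(c-p)\}$$

has exactly $r(c)/2$ elements. For $p\in R_c$ put $\tau(p)=a(p,c-p)\in\Phi$. The next lemma says that $R_c$ projects onto a convex arc with tangent slopes $\tau$.

**Lemma 5.** *If $p,p'\in R_c$ and $x(p)<x(p')$, then $\tau(p)<b(p,p')<\tau(p')$.*

*Proof.* For any distinct $p,p'\in R_c$, the $z$-terms cancel in the following sum:

$$0<D(p,p')+D(c-p,c-p')=\big(\eta(c-p)-\eta(p)\big)\big(x(p')-x(p)\big)\big(b(p,p')-\tau(p)\big).$$

The first factor is positive. This gives the first inequality, and exchanging $p$ and $p'$ gives the second. $\square$

To use Theorem 3 we must arrange the fibres into chains. By (2.5), the obstruction is a pair with both of its slopes in the same range. Call a subset of $P$ *$I$-flat* if $a(p,q),b(p,q)\in I$ for all distinct $p,q$ in it. The following lemma, proved in Section 4, is the heart of the argument.

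**Lemma 6.** *For every integer $h\ge1$ there is an integer $s=s(h)$ with the following property. To each $p\in P$ one can assign a set $\mathcal B(p)$ of ranges so that:*

1. *$\mathcal B(p)$ contains every ancestor of each of its members, and contains no singleton;*
2. *$|\mathcal B(p)|\lesssim_h N^{12/h}L$;*
3. *every $I$-flat set of $s$ points contains a point $p$ with $I\in\mathcal B(p)$.*

Fix $\kappa>0$ and an integer $h>12/\kappa$. Constants may now depend on $\kappa$ and $h$.

Let $\mathcal I(p)$ consist of the root and all children of members of $\mathcal B(p)$. Then $\mathcal B(p)\subset\mathcal I(p)$ and $|\mathcal I(p)|\le2|\mathcal B(p)|+1$. Put $P_I=\{p\in P:I\in\mathcal I(p)\}$.

Our family $\Omega$ of *cells* consists of the pairs $(I,P_I)$ and the pairs $(I,P_I\cap C)$, where $C$ runs over the $I$-boxes. Empty cells are omitted. The total size of the cells satisfies

$$S\le(9L^2+1)\sum_{p\in P}|\mathcal I(p)|\lesssim N^{1+12/h}L^3. \tag{3.2}$$

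### The weighted incidences

Let $m\ge4(2Ls)^2$, and suppose that $\mathcal C=\{c:\ m\le r(c)<2m\}$ is nonempty. We shall prove

$$\sum_{c\in\mathcal C}r(c)^2\lesssim N^{2+2\kappa}\,\Lambda\big(O(N^{1+\kappa}/m)\big). \tag{3.3}$$

Fix $c\in\mathcal C$. For $p\in R_c$, let $I_1(p)$ be the range of least depth that contains $\tau(p)$ and is not in $\mathcal B(p)$. Define $I_2(p)$ in the same way with $\mathcal B(c-p)$. These ranges exist by Lemma 6(1). The range $I_1(p)$ and its ancestors belong to $\mathcal I(p)$, and $I_2(p)$ and its ancestors belong to $\mathcal I(c-p)$.

Consider the set $\{p\in R_c:\ I_1(p)=I\}$. By Lemma 5, all its chord slopes $b(p,p')$ lie in $I$. By (2.5), each of its antichains for $\prec_I$ is $I$-flat, and so has fewer than $s$ points by Lemma 6(3). Dilworth's theorem [Di50] states that a finite partially ordered set can be partitioned into as many chains as the size of its largest antichain. We may therefore partition this set into at most $s$ numbered chains. By (2.5), each chain is ordered by increasing $x$.

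Do the same for the sets $\{c-p:\ p\in R_c,\ I_2(p)=I\}$. This is legitimate because $b(c-p,c-p')=b(p,p')$.

Colour $p\in R_c$ by the depths of $I_1(p)$ and $I_2(p)$, together with the numbers of the chains containing $p$ and $c-p$. There are at most $(2Ls)^2$ colours. Order each colour class by $x$. A *link* is a triple $(c,p,p')$ in which $p'$ immediately follows $p$ in a colour class of $R_c$. If $Q$ is the total number of links, then

$$Q\ge|\mathcal C|\big(m/2-(2Ls)^2\big)\ge|\mathcal C|\,m/4. \tag{3.4}$$

Assign to each link a *first cell*, as follows.

* If $I_1(p)=I_1(p')=I$, then $p\prec_Ip'$. Take $(I,P_I\cap C)$, where $C$ is the $I$-box that this pair fits.
* Otherwise, let $I$ be the deepest range containing both $\tau(p)$ and $\tau(p')$, and take $(I,P_I)$. Here $I$ is a common ancestor of $I_1(p)$ and $I_1(p')$, since those are distinct ranges of the same depth.

In both cases the cell contains $p$ and $p'$, and by Lemma 5 the vector $p'-p$ is incident to it. Define the *second cell* in the same way, using $I_2$ and the pair $(c-p',c-p)$. That pair has the same difference $p'-p$.

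Now fix a vector $e$, an element $c\in\mathcal C$ and a colour class of $R_c$. We count the links of this class whose first cell is incident to $e$. The range $I$ of such a cell contains the slope of $e$, which leaves at most $2L$ choices. For each choice there are two kinds of link.

* Links of the first kind join consecutive points of the colour class with $I_1=I$. These points form a single chain for $\prec_I$, so Theorem 3 allows at most $3L^2$ such links.
* At a link of the second kind, $\tau$ passes from the left child of $I$ to the right child. Since $\tau$ is increasing, this happens at most once.

The same count applies to second cells.

For $i=1,2$, give each cell a weight equal to the number of links having it as their $i$-th cell. Both systems of weights sum to $Q$. Summing the preceding count over colours and over $c$, we see that both satisfy the hypothesis of Theorem 4 with

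$$W=2L(3L^2+1)(2Ls)^2|\mathcal C|\lesssim L^5|\mathcal C|.$$

By (3.2) and (3.4),

$$V=\frac{4SW}{Q}\lesssim\frac{SL^5}{m}\lesssim\frac{N^{1+\kappa}}{m}. \tag{3.5}$$

Let $\Omega_1',\Omega_2'$ be the two subfamilies provided by Theorem 4, and let $g_1,g_2$ be the corresponding functions. At least $Q/2$ links have their first cell in $\Omega_1'$ and their second cell in $\Omega_2'$. A link is determined by the two pairs $(p,p')$ and $(c-p',c-p)$, which have a common difference $e$. Therefore, by Cauchy–Schwarz and (2.6),

$$\frac Q2\le\sum_eg_1(e)g_2(e)\le S\,V\Lambda(V).$$

Finally, (3.4) gives

$$\sum_{c\in\mathcal C}r(c)^2\le4m^2|\mathcal C|\le16\,mQ\le32\,m\,S\,V\Lambda(V).$$

Together with (3.2) and (3.5), this proves (3.3).

### The induction

Let $\theta\in[0,1]$ be the infimum of those $t\ge0$ for which $\Lambda(N)\lesssim N^t$. Suppose that $\theta>0$, and let $P$ be a cap with $N$ points, where $N$ is large.

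The sums with $r(c)<N^{\theta/2}$ contribute at most $N^{2+\theta/2}$ to $E(P)$. The remaining sums fall into $O(L)$ classes $m\le r(c)<2m$ with $m\ge N^{\theta/2}$. For large $N$, (3.3) applies to each class. Using $\Lambda(V)\lesssim V^{\theta+\kappa}$ for $V\geq1$, we obtain

$$\frac{E(P)}{N^2}\lesssim N^{\theta/2}+L\,N^{\,2\kappa+(1+\kappa-\theta/2)(\theta+\kappa)}.$$

As $\kappa\to0$, the last exponent tends to $\theta-\theta^2/2$. A sufficiently small fixed $\kappa$ therefore gives $\Lambda(N)\lesssim N^{\theta-\theta^2/4}$, contrary to the definition of $\theta$. Hence $\theta=0$, which is (3.1). This proves Theorem 1, subject to Lemma 6 and Theorem 4. $\square$

## Section 4: Proof of Lemma 6

We show that every sufficiently large set contains a seven-point configuration of one of a small number of types. We then show that a given point is the centre of flat configurations of a given type for at most three ranges of each depth.

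Let $B=\lceil N^{1/h}\rceil$. Number the points of $P$ from $0$ to $N-1$ in order of increasing $x$, and write these numbers with $h$ digits in base $B$. For $q\ne p$, the *$x$-address of $q$ from $p$* consists of the first position at which their digits differ, together with the digit of $q$ in that position. Given $p$, there are at most $hB$ addresses. The points with a given address are consecutive in the $x$-order and lie on one side of $p$. Define *$\eta$-addresses* in the same way. This is the usual range-tree decomposition.

A *pattern centred at $p$* is a sequence $q_{-3},\dots,q_3$ of points of $P$, with $q_0=p$ and $x$ increasing, such that:

* (i) $\eta$ is monotone along the sequence;
* (ii) the six points other than $p$ have distinct $x$-addresses and distinct $\eta$-addresses from $p$;
* (iii) for some signs $\sigma,\omega\in\{1,-1\}$,

$$|x(q_{3\sigma})-x(p)|\le2|x(q_\sigma)-x(p)|,\qquad|\eta(q_{3\omega})-\eta(p)|\le2|\eta(q_\omega)-\eta(p)|.$$

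The *type* of a pattern records its twelve addresses and a choice of $\sigma,\omega$. For given $p$ there are at most $4(hB)^{12}$ types.

Let $\mathcal B(p)$ be the set of ranges $I$ for which there is an $I$-flat pattern centred at $p$. Property (1) is immediate, since $a(p,q)\ne b(p,q)$.

**Property (3).** It suffices to show that any set of $s(h)$ points contains a pattern. Order the points by $x$. Colour each pair by three pieces of data: the first position at which their $x$-digits differ, the first position at which their $\eta$-digits differ, and whether $\eta$ increases. There are at most $2h^2$ colours.

In a monochromatic set, $\eta$ is monotone. Moreover, in each of the two expansions, the points agree before one fixed position and have pairwise distinct digits in that position. So (i) and (ii) hold for any seven of them.

Next colour each triple $q,q',q''$, taken in $x$-order, according to which of the following two inequalities hold:

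$$|x(q')-x(q)|\ge|x(q'')-x(q')|,\qquad|\eta(q')-\eta(q)|\ge|\eta(q'')-\eta(q')|.$$

By Ramsey's theorem for pairs and then for triples [Ra30], if $s$ is large enough in terms of $h$, there are seven points $q_{-3},\dots,q_3$ that are monochromatic for both colourings.

If the first inequality holds for all their triples, apply it to $q_0,q_1,q_3$ and take $\sigma=1$. If it fails for all their triples, use $q_{-3},q_{-1},q_0$ and take $\sigma=-1$. The sign $\omega$ is found in the same way. This gives (iii).

**Property (2).** Fix $p$, a type and a depth. Suppose that $I\ne I'$ are ranges of this depth, and that there are an $I$-flat pattern $(q_j)$ and an $I'$-flat pattern $(q_j')$ of this type, both centred at $p$. The intervals $[I^-,I^+]$ and $[I'^-,I'^+]$ are disjoint. Writing $\ell(I)=I^+-I^-$, we claim that

$$\operatorname{dist}(I,I')\le\min\big(\ell(I),\ell(I')\big). \tag{4.1}$$

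Take $q=q_j$ and $q'=q'_k$, where $j$ and $k$ are nonzero and have the same sign. Put

$$X=x(q)-x(p),\quad H=\eta(q)-\eta(p),\quad a=a(p,q),\quad b=b(p,q),$$

and define $X',H',a',b'$ from $q'$ in the same way. By (2.1)–(2.3),

$$HX'(b'-a)\le D(q,p)+D(p,q')\le HX(b-a)+H'X'(b'-a'). \tag{4.2}$$

The type determines whether $\eta$ increases or decreases along the patterns. Suppose that it increases. Then $HX'$, $X/X'$ and $H'/H$ are positive, and (2.3) gives $b>a$ and $b'>a'$. Dividing (4.2) by $HX'$, we get

$$b'-a\le\frac X{X'}\,(b-a)+\frac{H'}H\,(b'-a'). \tag{4.3}$$

If $\eta$ decreases, the same statements hold with all four slopes replaced by their negatives. The argument below then applies with the slope axis reversed. So we may assume (4.3). By the symmetry of (4.1), we may also assume that $I$ lies to the left of $I'$, so that $\operatorname{dist}(I,I')\le a'-b$.

The two patterns have the same addresses. Hence, by (ii), if $j,k$ have the same sign and $0<|j|<|k|$, then the $j$-th point of either pattern is strictly closer to $p$ than the $k$-th point of either pattern. This holds both in $x$ and in $\eta$.

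First choose $q=q_{2\sigma}$ and $q'=q'_\sigma$. Then $H'/H<1$, and

$$|X|<|x(q'_{3\sigma})-x(p)|\le2|X'|.$$

So (4.3) gives $b'-a\le2(b-a)+(b'-a')$, that is,

$$a'-b\le b-a\le\ell(I).$$

Next choose $q=q_\omega$ and $q'=q'_{2\omega}$. Then $X/X'<1$, and

$$|H'|<|\eta(q_{3\omega})-\eta(p)|\le2|H|.$$

So (4.3) gives $b'-a\le(b-a)+2(b'-a')$, that is,

$$a'-b\le b'-a'\le\ell(I').$$

This proves (4.1).

If there were four such ranges $I_1,I_2,I_3,I_4$, listed from left to right, then (4.1) would give

$$\ell(I_2)<\operatorname{dist}(I_1,I_3)\le\ell(I_3)<\operatorname{dist}(I_2,I_4)\le\ell(I_2),$$

which is impossible. There are therefore at most three ranges for each type and depth, and

$$|\mathcal B(p)|\le3\cdot4(hB)^{12}\cdot2L\lesssim_hN^{12/h}L. \qquad\square$$

## Section 5: Discrete restriction, Andrews' theorem and convex functions

We begin with the proof of Corollary 2. Normalise so that $\sum|\gamma_p|^2=1$. The terms with $|\gamma_p|\le1/N$ have a sum bounded by $1$. Divide the others among the $O(\log 2N)$ sets

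$$P_j=\{p:\ 2^{-j-1}<|\gamma_p|\le2^{-j}\}.$$

Each $P_j$ is in convex position and has at most $4^{j+1}$ points. Expanding the fourth power and using (1.5), we get

$$\Big\|\sum_{p\in P_j}\gamma_pe^{2\pi ip\cdot t}\Big\|_4^4\le2^{-4j}E(P_j)\lesssim N^\epsilon.$$

The triangle inequality now gives (1.6), after renaming $\epsilon$.

Next let $P$ be the vertex set of a convex lattice polytope $K$ of volume $V>0$. Triangulate $2K$ using all its lattice points. Every tetrahedron has volume at least $1/6$, so $2K$ contains $O(V)$ lattice points. These include $P+P$, and (1.3) yields

$$N\lesssim V^{1/2+\epsilon}.$$

The lattice is not essential. For any finite $G\subset\mathbb R^3$, (1.3) shows that a subset of $G$ in convex position has $O(|G+G|^{1/2+\epsilon})$ points. There is also a version with an arbitrary second summand.

**Corollary 7.** *If $P\subset\mathbb R^3$ consists of $N$ points in convex position and $G\subset\mathbb R^3$ is finite and nonempty, then*

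$$|P+G|\gtrsim N^{1-\epsilon}|G|^{1/2}.$$

*Proof.* By Cauchy–Schwarz, the equation $p-p'=g'-g$, with $p,p'\in P$ and $g,g'\in G$, has at most $E(P)^{1/2}E(G)^{1/2}\lesssim N^{1+\epsilon}|G|^{3/2}$ solutions. By Cauchy–Schwarz again, it has at least $N^2|G|^2/|P+G|$ solutions. $\square$

The estimate is sharp up to $N^\epsilon$ when $P$ is the set (1.2) and $G$ is a lattice box of dimensions $n\times n\times n^2$.

Theorem 1 also bounds the number of solutions of a single equation, once an equation for the indices is adjoined as in [IRT03].

**Corollary 8.** *For any strictly convex $F:\mathbb R^2\to\mathbb R$, the equation*

$$F(u_1)+F(u_2)=F(u_3)+F(u_4),\qquad u_1,\dots,u_4\in\{1,\dots,n\}^2,$$

*has $O(n^{6+\epsilon})$ solutions, uniformly in $F$.*

*Proof.* The $n^2$ points $(u,F(u))$ form a set $P$ in convex position. The vector $v=u_1+u_2-u_3-u_4$ takes $O(n^2)$ values. For each of them, the number of solutions is

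$$\sum_cr(c)\,r\big(c-(v,0)\big)\le E(P)\lesssim n^{4+\epsilon}. \qquad\square$$

The function $F(u)=|u|^2$ shows that the exponent $6$ cannot be lowered.

In $\mathbb R^d$ with $d\ge4$, the lattice paraboloid has energy $\gtrsim N^{3-2/(d-1)}$. It is natural to expect that no set in convex position exceeds this by more than a factor $N^\epsilon$. Our argument uses the fact that the fibres are curves, and it leaves that question open.

## Appendix: Proof of Theorem 4

Write $\beta(\lambda)$ for the weight of $\lambda$. The average weight per point of the family is $Q/S$. Let $\Omega'$ consist of the members that carry at least a quarter of their share:

$$\beta(\lambda)\ge\frac{Q}{4S}\,|C_\lambda|.$$

The remaining members have total weight at most $Q/4$.

Write $\lambda\sim e$ if $\lambda\in\Omega'$ and $e$ is incident to $(I_\lambda,C_\lambda)$. For every $e$,

$$\sum_{\lambda\sim e}|C_\lambda|\le\frac{4S}Q\sum_{\lambda\sim e}\beta(\lambda)\le V.$$

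In particular, every member that contributes to $g$ has $|C_\lambda|\le V$, and so $E(C_\lambda)\le\Lambda(V)|C_\lambda|^2$.

Put $r_\lambda(e)=|\{w\in C_\lambda:w+e\in C_\lambda\}|$. By Cauchy–Schwarz,

$$g(e)^2\le V\sum_{\lambda\sim e}\frac{r_\lambda(e)^2}{|C_\lambda|}.$$

Sum over $e$ and use $\sum_er_\lambda(e)^2=E(C_\lambda)$. This gives

$$\sum_eg(e)^2\le V\Lambda(V)\sum_\lambda|C_\lambda|=S\,V\Lambda(V). \qquad\square$$
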